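\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.7cm]{geometry}
\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}

\newcommand{\calM}{\mathcal{M}}
\newcommand{\calA}{\mathcal{A}}
\newcommand{\calB}{\mathcal{B}}
\newcommand{\calC}{\mathcal{C}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\dT}{\mathrm{d}_{\mathrm{T}}}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\Ext}{Ext}

\title[The diameter of moduli space]{The Teichm\"uller diameter of the thick part of moduli space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the thick part of the moduli space of closed hyperbolic surfaces of genus $g$ has Teichm\"uller diameter $\log(g)+O(\log\log(g))$, and that all of it lies within distance $\frac12\log(g)+O(\log\log(g))$ of one explicit surface. We also prove Negami's conjecture on joint crossing numbers up to a power of $\log(g)$.
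\end{abstract}

\maketitle

\section{Introduction}

Hyperbolic surfaces of the same large genus can have very different shapes. Write $\calM_g$ for the moduli space of closed oriented hyperbolic surfaces of genus $g$. A surface of systole $1$ can have diameter of order $g$. At the other extreme, Budzinski, Curien and Petri \cite{BCP} showed that the smallest diameter is asymptotic to $\log(g)$, and Mathien and Petri \cite{MP} refined the upper bound to
\begin{equation}\label{eq:MP}
\min_{X\in\calM_g}\diam(X)\le \log(g)+25\log\log(g)+O(1).
\end{equation}
It is natural to ask how far apart these extremes are, and whether any two surfaces can be much further apart. We measure this with the Teichm\"uller distance $\dT(X,Y)=\frac12\log(K)$, where $K$ is the least dilatation of a quasiconformal homeomorphism $X\to Y$. Pinching a curve leads infinitely far away, so one restricts to the \textbf{thick part} $\calM_g^{\eps}$, which consists of the surfaces of systole at least $\eps$.

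The closest earlier result is the theorem of Rafi and Tao \cite{RT} that, for small $\eps$,
\[
\diam(\calM_g^{\eps})\asymp\log(g/\eps).
\]
For fixed $\eps$, this says that the worst dilatation lies between two unspecified powers of $g$. The growth of the Weil--Petersson diameter was studied by Cavendish and Parlier \cite{CP}, and its order was recently found by Wu \cite{Wu}.

In this paper we determine the leading term of the Teichm\"uller diameter, with an error of the same order as in \eqref{eq:MP}, and we find a center.

\begin{thm}\label{thm:main}
For every $\eps\in(0,1]$ there is a constant $C>0$ such that, for all $g\ge3$,
\[
\log(g)-C\le\diam(\calM_g^{\eps})\le\log(g)+C\log\log(g).
\]
Moreover, there is an explicit surface $Z_g$ of systole $1$ such that
\[
\dT(X,Z_g)\le\tfrac12\log(g)+C\log\log(g)\qquad\text{for all }X\in\calM_g^{\eps}.
\]
\end{thm}

So the worst dilatation is $g^2$, up to powers of $\log(g)$. Up to the error term, it already occurs between the two extremes above. Let $N_g$ be a \textbf{necklace}: a surface glued from pairs of pants with cuffs of length $1$, in such a way that for each $i\in\{1,\ldots,g-1\}$ one cuff cuts off the first $i$ handles.

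\begin{cor}\label{cor:min}
There is a universal constant $C>0$ such that every surface $X$ of minimal diameter in $\calM_g$, with $g\ge 3$, satisfies
\[
\dT(X,N_g)\ge\log(g)-26\log\log(g)-C.
\]
\end{cor}

\begin{proof}
Insert \eqref{eq:MP} into the second inequality of Proposition \ref{prop:lower}.
\end{proof}

The upper bound has a combinatorial counterpart. Suppose that two graphs with $n$ and $n'$ edges are embedded in a closed orientable surface of genus $g$. Negami \cite{Neg} proved that, after a homeomorphism is applied to one of them, they cross $O(g\,nn')$ times. He conjectured that the factor $g$ can be dropped. See \cite{FHM} for the history of this problem; to our knowledge, the linear dependence on $g$ had not been improved.

\begin{thm}\label{thm:negami}
There is a universal constant $C>0$ with the following property. If $G$ and $G'$ are graphs with $n$ and $n'$ edges, embedded in a closed orientable surface of genus $g\ge3$, then there is a homeomorphism $f$ of the surface such that $f(G)$ and $G'$ cross at most $\log(g)^C\, nn'$ times.
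\end{thm}

The surface $Z_g$ is built on a balanced binary tree with $g$ leaves. Each leaf is a one-holed torus, the tori are joined by pairs of pants according to the tree, all cuffs have length $1$, and all twists are zero. So $Z_g$ is tiled by $4g-4$ congruent right-angled hexagons. If a graph is embedded in $Z_g$ in general position, its \textbf{crossing matrix} $M$ has a row for each edge $e$ of the graph and a column for each side $\tau$ of the tiling, and $M(e,\tau)$ is the number of times $e$ crosses $\tau$. We write $\|M\|$ for the $\ell^2$ operator norm. Both theorems come from the following statement.

\begin{thm}\label{thm:draw}
There is a universal constant $C>0$ with the following property. Let $G$ be a connected graph with $n$ edges and first Betti number at least $g$, embedded in a closed oriented surface of genus $g\ge3$. Then there is an orientation preserving homeomorphism to $Z_g$ for which the crossing matrix of the image of $G$ satisfies
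\[
\|M\|\le\log(g)^C\sqrt n .
\]
\end{thm}

Surfaces modelled on trees also serve as base points in \cite{RT}. There they are reached by $O(\log(g))$ rounds of simultaneous Whitehead moves, and a constant is lost in each round. We instead cut handles off a chord diagram. This operation is classical, and Lazarus, Pocchiola, Vegter and Verroust \cite{LPVV} used it to control crossings. The new point is the order in which we cut. A random half of the boundary contains both ends of a quarter of the chords, so we can replace one subsurface by four others with half the boundary length each. This preserves the sum of the squared lengths, up to a factor $1+O(1/\log(g))$ per step.

We do not know whether the $\log\log(g)$ terms in Theorem \ref{thm:main} are needed, and we do not obtain the analogous result for Thurston's Lipschitz metric. Our arguments also leave open whether the $\log\log(g)$ term in \eqref{eq:MP} is needed.

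Section \ref{sec:lower} contains the lower bounds. In Section \ref{sec:nested} we construct a nested family of subsurfaces adapted to a given system of arcs. In Section \ref{sec:draw} we transfer this family to $Z_g$, which gives Theorems \ref{thm:draw} and \ref{thm:negami}. Section \ref{sec:proof} turns the bound on the crossing matrix into a bound on the Teichm\"uller distance.

The letters $c$ and $C$ denote positive constants that may change from line to line. They are universal except in Section \ref{sec:proof}, where they may depend on $\eps$. A quantity is \textbf{polylogarithmic} if it is at most $\log(g)^C$. We use Schur's test several times: the squared norm of a nonnegative matrix is at most its largest row sum times its largest column sum.

\section{Balanced curves}\label{sec:lower}

We call a simple closed curve \textbf{balanced} if it cuts the surface into two parts, each of genus at least $g/3$. A necklace has many disjoint short balanced curves, while a well connected surface has no short one. This forces the two to be far apart.

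\begin{prop}\label{prop:lower}
If $X\in\calM_g$ has Cheeger constant $h$ and diameter $D$, then
\[
\dT(X,N_g)\ge\log(g)+\log(h)-C
\]
and
\[
\dT(X,N_g)\ge2\log(g)-D-\log(D)-C .
\]
\end{prop}

\begin{proof}
Let $\lambda$ be the length of a shortest balanced geodesic $\gamma$ on $X$. Using the hyperbolic metric as a test metric, the family of all balanced curves on $X$ has extremal length at least $\lambda^2/(4\pi g)$. On $N_g$, at least $g/6$ cuffs are balanced. Their standard collars \cite{Bus} are disjoint annuli of a fixed modulus, so the corresponding family on $N_g$ has extremal length at most $C/g$. A $K$-quasiconformal homeomorphism sends one family to the other and changes extremal length by a factor at most $K$. Hence $K\ge c\lambda^2$, that is,
\[
\dT(X,N_g)\ge\log(\lambda)-C .
\]

Both sides of $\gamma$ have area at least $2\pi g/3$. So $\lambda\ge chg$, which gives the first inequality.

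For the second, take points $x$ and $y$ to the left and to the right of $\gamma$. A shortest path from $x$ to $y$ crosses $\gamma$ from left to right, at a point $p$ and an angle $\theta\in(0,\pi)$. The distances $s$ and $t$ from $p$ to $x$ and $y$ satisfy $s+t\le D$. The map $(p,\theta,s,t)\mapsto(x,y)$ has Jacobian $\sinh(s+t)\sin(\theta)$, so
\[
(2\pi g/3)^2\le 2\lambda\int_0^D r\sinh(r)\,dr\le2\lambda De^D .
\]
This gives the second inequality.
\end{proof}

\section{Nested subsurfaces}\label{sec:nested}

In this section, $S$ is a compact oriented surface of genus $g\ge3$ with one boundary component, and $\calA$ is a family of $n\ge g$ disjoint arcs in $S$. Arcs are properly embedded, and they may be parallel or inessential. The genus of a disconnected surface is the sum of the genera of its components.

A family of disjoint separating simple closed curves cuts $S$ into \textbf{pieces}. Its \textbf{depth} is the largest number of curves that separate a point from $\partial S$. For $a\in\calA$ and a piece $P$, let $m(a,P)$ be the number of components of $a\cap P$. The aim of the section is the following decomposition.

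\begin{prop}\label{prop:nested}
There is a family of disjoint separating simple closed curves in $S$, transverse to $\calA$, such that
\begin{enumerate}
\item its depth is at most $\log(g)+1$;
\item the genus and the number of boundary components of every piece are polylogarithmic;
\item the matrix $m$ satisfies $\|m\|\le\log(g)^C\sqrt n$.
\end{enumerate}
\end{prop}

For bounded $g$ the empty family works. We may therefore assume that $\eta=1/\log(g)$ is at most $1/10$. We set
\[
q=\lceil C_0\eta^{-2}\rceil,\qquad s=100q,\qquad u=4s/\eta,
\]
where $C_0$ is a large universal constant. These three numbers are polylogarithmic.

We first set up the chord diagram. Extend $\calA$ to a system of arcs that cuts $S$ into disks, choose a spanning tree of the dual graph, and take parallel copies of the arcs that are not dual to an edge of this tree. This gives $2g$ disjoint arcs, disjoint from $\calA$, that cut $S$ into a single disk. We call them \textbf{chords}. The $2n$ endpoints of the arcs of $\calA$ are called \textbf{beads}.

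We will repeatedly remove parts of $S$, and we write $R$ for what remains. The surface $R$ will always be connected with one boundary component, and the remaining chords will cut it into a disk. Every arc of $\calA$ will meet $R$ in a single arc, so the beads can always be regarded as points of $\partial R$.

Two chords are \textbf{linked} if their ends alternate along $\partial R$. To \textbf{cut} a linked pair is to remove a thin neighborhood of both chords. If their ends divide $\partial R$ into consecutive intervals $A_1,A_2,A_3,A_4$, then the new boundary is the single circle $A_1,A_4,A_3,A_2$, and the genus drops by one.

Let $I\subset\partial R$ be a finite union of disjoint closed intervals. A chord \textbf{lies in} $I$ if both its ends do. For a set $\calC$ of such chords, let $\gamma(I,\calC)$ be the genus of a regular neighborhood of $I\cup\calC$. We define $\gamma(\calC)$ in the same way, with $\partial R$ in place of $I$. We will use four elementary facts.

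\begin{itemize}
\item[(F1)] We have $\gamma(\calC)=0$ if and only if no two chords of $\calC$ are linked. Adding a chord to $\calC$ raises $\gamma(\calC)$ by at most one, and cutting a linked pair of $\calC$ lowers it by exactly one. If $\calC$ is the set of all remaining chords, then $\gamma(\calC)$ is the genus of $R$.
\item[(F2)] If $I$ consists of $k$ intervals, then $\gamma(I,\calC)\le\gamma(\calC)\le\gamma(I,\calC)+k$. Indeed, one neighborhood is obtained from the other by attaching $k$ bands.
\item[(F3)] Cutting a linked pair that lies in $I$ leaves the components of $\partial R\setminus I$ intact. So $I$ turns into a union of the same number of intervals, carrying the same beads, and we keep calling it $I$. If $I'$ is disjoint from $I$, then $\gamma(I',\calC')$ does not change.
\item[(F4)] If a chord $x$ is linked to neither member of a linked pair, then cutting the pair does not change which chords are linked to $x$. Indeed, the pair lies on one side of $x$, and the cut only rearranges that side.
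\end{itemize}

A set of chords may carry no genus at all, so we cannot measure progress by the genus that we remove. Instead we will \textbf{mark} chords, and keep the marked chords unlinked as far as possible. Initially no chord is marked.

A \textbf{block} is a finite union $I$ of disjoint closed intervals of $\partial R$, whose endpoints avoid the beads and the chords, such that every marked chord has either both ends or no end in $I$. We write $\calC(I)$ for the set of marked chords lying in $I$, and we call $I$ \textbf{clean} if $\gamma(\calC(I))=0$. To \textbf{clean} $I$ is to cut linked pairs of $\calC(I)$ until none is left. By (F1), this takes exactly $\gamma(\calC(I))$ cuts.

The construction rests on the following way of halving a block. We prove it at the end of the section.

\begin{lem}\label{lem:split}
Let $I$ be a clean block with at most $s$ intervals, at most $b$ beads and at least $k$ unmarked chords, where $b,k\ge q$. Then the interior of $I$ contains two disjoint blocks, each of which has at most $s$ intervals, at most $(\frac12+\eta)b$ beads and at least $(\frac14-\eta)k$ unmarked chords. Every chord of $\calC(I)$ lies in one of them.
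\end{lem}

We apply this lemma recursively. Fix an integer $J\ge0$ with $4^Ju\le2g$, so that $J\le\log(g)$. For $0\le j\le J$, put
\[
b_j=2n\left(\tfrac12+\eta\right)^j\qquad\text{and}\qquad k_j=u\,(4+40\eta)^{J-j}.
\]
Since $\eta J\le1$ and $n\ge g$, we have
\begin{equation}\label{eq:sizes}
u\le \sqrt{2gu}\le b_j\le2e^2\,2^{-j}n\qquad\text{and}\qquad 4^{J-j}u\le k_j\le e^{10}\,4^{J-j}u .
\end{equation}
A block $I$ is \textbf{admissible at level $j$} if it has at most $s$ intervals, at most $b_j$ beads and at least $k_j$ unmarked chords, and if $\gamma(I,\calC(I))=0$. A \textbf{call of level $j$} on such a block consists of the following steps.

\begin{enumerate}
\item Let $I_0$ be the block as it is at the start of the call, and put $T=\emptyset$. Suppose that some chord $x$ lying in $I$ joins two different components of $I_0\cup T$ and is linked to a chord $y$ lying in $I$. Then mark $x$ and $y$, add them to $T$, and cut them. Repeat this for as long as possible. Then clean $I$.
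\item If $j=J$, mark one more chord lying in $I$, and clean $I$.
\item If $j<J$, do the following twice. Split $I$ using Lemma \ref{lem:split}, make a call of level $j+1$ on each of the two blocks in turn, and clean $I$.
\end{enumerate}

We refer to the four calls in step (3) as the \textbf{children} of the call. The purpose of step (1) will appear in Lemma \ref{lem:surfaces}.

\begin{lem}\label{lem:call}
A call of level $j$ on an admissible block can be carried out, and it leaves the block clean. Not counting its descendants, it cuts at most $7s$ pairs. Counting its descendants, it marks at least $4^{J-j}$ and at most $4s\cdot 4^{J-j}$ previously unmarked chords.
\end{lem}

\begin{proof}
We use induction on $J-j$. At the start, $\gamma(\calC(I))\le s$ by (F2). Each repetition in step (1) lowers the number of components of $I_0\cup T$, so there are at most $s$ of them. Each raises $\gamma(\calC(I))$ by at most one, by (F1). Hence the cleaning in step (1) takes at most $2s$ cuts. If $j=J$, an unmarked chord is still available because $k_J=u>2s$, and the last cleaning takes at most one cut.

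Suppose that $j<J$. Step (1) marks at most $2s$ chords. Every call marks at most $2s+1$ chords itself, so the total marked by the call and its descendants is at most
\[
(2s+1)(1+4+\cdots+4^{J-j})\le4s\cdot4^{J-j}\le\eta k_j .
\]
Thus $I$ has at least $(1-\eta)k_j\ge q$ unmarked chords at both splittings. Since $\eta\le1/10$,
\[
\left(\tfrac14-\eta\right)(1-\eta)k_j=(1-4\eta)(1-\eta)(1+10\eta)\,k_{j+1}\ge k_{j+1}.
\]
The block $I$ is clean when it is split. So the two smaller blocks $I_1$ and $I_2$ satisfy $\gamma(I_i,\calC(I_i))=0$, and they are admissible at level $j+1$. By (F3), the call on $I_1$ does not affect the admissibility of $I_2$.

Each of these two calls leaves its block clean. By (F2) and (F3), once both have finished we again have $\gamma(I_i,\calC(I_i))=0$ for $i=1,2$. Applying (F2) to $I_1\cup I_2$ gives $\gamma(\calC(I))\le2s$. So each cleaning in step (3) takes at most $2s$ cuts, and the call cuts at most $s+2s+2s+2s$ pairs itself. Finally, it has $4^{J-j}$ descendants of level $J$, each of which marks a new chord.
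\end{proof}

Next we turn calls into subsurfaces. For a call $v$, let $I_v$ be its block at the start, and let $d_v$ be the number of pairs cut by $v$ and its descendants.

\begin{lem}\label{lem:surfaces}
To every call $v$ one can associate a subsurface $S_v\subset S$ such that
\begin{enumerate}
\item $S_v$ has at most $s$ components, each with one boundary component, and its genus lies between $d_v-s$ and $d_v$;
\item $S_v$ meets $\calA$ in one arc for each bead of $I_v$;
\item the subsurfaces of the children of $v$ lie in the interior of $S_v$, and calls that do not overlap in time have disjoint subsurfaces.
\end{enumerate}
\end{lem}

\begin{proof}
Let each call remove a thin strip along its block when it starts, and another when it ends. This has no effect on the chord diagram. The part $\widehat S_v$ of the surface that is removed during $v$ is then a regular neighborhood of $I_v\cup D_v$, where $D_v$ is the set of the $2d_v$ chords cut during $v$. After shrinking them slightly, the surfaces $\widehat S_v$ satisfy (2) and (3), and they have at most $s$ components. By (F1) we have $\gamma(D_v)=d_v$ at the start of the call. So by (F2) the genus of $\widehat S_v$ lies between $d_v-s$ and $d_v$.

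It remains to reduce the number of boundary components. When the repetitions of step (1) end, a chord lying in the block that joins two components of $I_v\cup T$ is linked to no chord lying in the block. By (F4) this remains true throughout the call, so such a chord is never cut. Hence two intervals of $I_v$ that belong to the same component of $\widehat S_v$ are connected in $I_v\cup T$.

Furthermore, every boundary component of $\widehat S_v$ contains an interval of $I_v$. Otherwise it would be a whole component of $\partial R$ at the end of the call. This is impossible, since $\partial R$ is connected and contains the intervals complementary to the block.

The chords of $T$ are arcs in $\widehat S_v$ with their ends on $I_v$. By the last two paragraphs, they connect all boundary components of each component of $\widehat S_v$. Choose a subset of $T$ that forms a spanning tree on these boundary components, in each component, and cut $\widehat S_v$ along it. The result $S_v$ has the same genus, and one boundary component per component. These arcs are disjoint from $\calA$. They are also disjoint from the subsurfaces of the children, because their neighborhoods were removed before any child started.
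\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:nested}]
Let $U\le2g$ be the current number of unmarked chords. As long as $U\ge e^{10}u$, we do the following. Take the largest $J$ with $e^{10}4^Ju\le U$, and make a call of level $0$ on the block obtained by removing a tiny interval from $\partial R$. We call this a \textbf{pass}. The block is clean, by Lemma \ref{lem:call} applied to the previous pass, so it is admissible by \eqref{eq:sizes}.

A pass lowers $U$ by at least $4^J\ge U/(4e^{10}u)$. The number $p$ of passes is therefore at most $Cu\log(g)$. At the end the marked chords are unlinked, so $R$ has genus less than $e^{10}u$ by (F1).

Take all boundary curves of all the $S_v$. They are disjoint and separating, and their depth is at most $\log(g)+1$.

The pieces belonging to a call $v$ are the components of $S_v$ with the subsurfaces of the children removed. There are at most $s$ of them, and each has at most $4s+1$ boundary components. By Lemmas \ref{lem:call} and \ref{lem:surfaces}, their total genus is at most
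\[
d_v-\sum_{v'\text{ child of }v}(d_{v'}-s)\le11s .
\]
The only other piece is the one containing $\partial S$. It has at most $ps+1$ boundary components and genus at most $e^{10}u+ps$. This proves (1) and (2).

For (3), let $\beta(a,v)$ be the number of beads of the arc $a$ in $I_v$. A bead of $I_v$ belongs to the blocks of at most two children of $v$. So $m(a,P)\le3\beta(a,v)$ for every piece $P$ belonging to $v$.

Restrict the matrix $\beta$ to the calls of level $j$ in one pass. A bead lies in at most $2^j$ of their blocks, so the row sums are at most $2^{j+1}$. The column sums are at most $b_j$. By \eqref{eq:sizes} and Schur's test, this submatrix has squared norm at most $4e^2n$. Summing over levels and passes gives
\[
\|\beta\|^2\le Cp\log(g)\,n .
\]
The piece containing $\partial S$ contributes a single column to $m$, with entries at most $2p+1$. Hence $\|m\|\le3\sqrt s\,\|\beta\|+(2p+1)\sqrt n$, which proves (3).
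\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:split}]
Select $\lceil k\rceil$ unmarked chords lying in $I$. Consider three sets of points on $\partial R$: the beads of $I$, the ends of the selected chords, and the endpoints of the intervals of $I$. Their sizes are at most $m_1=b$, $m_2=4k$ and $m_3=2s$, and each $m_i$ is at least $q$. We can therefore divide $\partial R$ into at most $3q$ intervals, which we call \emph{cells}, each containing at most $2m_i/q$ points of the $i$-th set.

Join two cells if a chord of $\calC(I)$ runs between them. These chords are unlinked, so this defines an outerplanar graph, which has at most $6q$ edges. For each edge, take in each of its two cells a smallest interval containing the ends of the corresponding chords, enlarged very slightly. The union of these two intervals is a \emph{cluster}.

Different clusters are disjoint. Indeed, suppose that two unlinked chords both run from a cell $A$ to a cell $B$. Then a third chord that starts between them in $A$, and is linked to neither, ends in $A$ or in $B$.

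The clusters defined so far leave at most $15q$ subintervals of cells uncovered, and we declare each of these to be a cluster as well. In total there are at most $21q$ clusters, made of at most $27q$ intervals. Each contains at most $4m_i/q$ points of the $i$-th set. Every chord of $\calC(I)$ has both its ends in one cluster. This is clear if it joins two cells. If it lies in one cell, then no end of a chord of $\calC(I)$ leaving that cell lies between its ends, and the claim follows.

Now color the clusters red or blue, independently and uniformly. For each color, count the beads of $I$ of that color, the selected chords with both ends of that color, and the endpoints of $I$ of that color. The expected values are at most $b/2$, at least $k/4$, and at most $s$.

Recoloring one cluster changes the $i$-th count by at most $4m_i/q$. By the Efron--Stein inequality, its variance is at most $Cm_i^2/q$. If $C_0$ is large enough, Chebyshev's inequality gives a coloring in which, for both colors and all $i$, the $i$-th count is within $\eta m_i/4$ of its mean.

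The red and the blue part of $I$, shrunk slightly, are then blocks with the required numbers of beads and unmarked chords. Each has at most $s+\eta s/2+54q\le2s$ endpoints, and hence at most $s$ intervals.
\end{proof}

\section{Drawings on the tree surface}\label{sec:draw}

We need a planar picture of $Z_g$. Remove from the Riemann sphere the disks of radius $1/4$ around $1,\ldots,g$, and glue in one-holed tori, which we call the \textbf{handles}. What remains of $\RR\cup\{\infty\}$ consists of $g$ \textbf{gaps}.

Split $\{1,\ldots,g\}$ into two intervals whose sizes differ by at most one, and continue in the same way down to singletons. For each proper subinterval obtained, draw a circle centered on $\RR$ that encloses exactly the corresponding handles. We take these circles to be disjoint, and for a singleton we take the boundary of the handle. The circles of the first two intervals are isotopic, and we discard the one that belongs to the larger interval (either one in case of a tie). We call the remaining circles \textbf{dyadic}. Each point is enclosed by at most $C\log(g)$ of them.

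The dyadic circles, together with one curve in each handle, form a pants decomposition. The surface $Z_g$ is obtained by giving all cuffs length $1$ and gluing without twist, so that the gaps are made of seams. By the collar lemma \cite{Bus}, $Z_g$ has systole $1$, as does $N_g$. A side of the hexagonal tiling is half of a dyadic circle, or a segment of a gap, or it lies inside a handle.

The pieces of Proposition \ref{prop:nested} are so small that any polynomial bound is good enough for them. Such a bound follows from a theorem of Matou\v{s}ek, Sedgwick, Tancer and Wagner \cite{MSTW}. It states that for any two systems of disjoint arcs in a compact orientable surface, with $k$ arcs in total, there is a homeomorphism fixing the boundary pointwise that moves one system so that it crosses the other at most $Ck^4$ times. The constant does not depend on the surface.

\begin{lem}\label{lem:crude}
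Let $P$ be a compact connected oriented surface with nonempty boundary, equipped with a cell decomposition with $k$ edges. Let $\calB$ be any finite family of disjoint arcs in $P$. Then there is an orientation preserving homeomorphism of $P$, preserving each boundary component, after which every arc of $\calB$ meets the edges at most $Ck^4$ times.
\end{lem}

\begin{proof}
Choose a spanning forest in which each tree meets $\partial P$ in exactly one vertex. Remove a thin neighborhood of the union of $\partial P$ and this forest. The result $P'$ is isotopic to $P$, and the other edges meet it in at most $k$ disjoint arcs. Use the isotopy to regard $\calB$ as a family of arcs in $P'$.

The essential arcs of $\calB$ form at most $Ck$ classes of parallel arcs. Apply the theorem of \cite{MSTW} to one representative of each class. Then place the other arcs alongside their representatives, and shrink the inessential ones towards the boundary. Finally, extend all arcs disjointly to $\partial P$, following $\partial P'$ at most once around. This adds at most $Ck$ crossings to each arc.
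\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:draw}]
Remove a disk neighborhood $\Delta$ of a spanning tree of $G$. This leaves a surface $S$ with one boundary component, in which the other edges form a family $\calA$ of at least $g$ and at most $n$ disjoint arcs. Apply Proposition \ref{prop:nested}, and discard the curves that bound disks in $S$. This preserves all three conclusions.

Each remaining curve bounds a subsurface of $S$ of positive genus, and these subsurfaces are nested or disjoint. Working from the outside in, assign to each of them an interval of $\{1,\ldots,g\}$ whose size is its genus. We do this so that nested subsurfaces get nested intervals, and disjoint subsurfaces get disjoint intervals. Draw disjoint circles centered on $\RR$ around the corresponding handles of $Z_g$, in general position. We call them the \emph{new circles}. Also remove a small disk from the interior of a hexagon near $\infty$, to play the role of $\Delta$.

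This cuts $Z_g$ into pieces. They have the same topological types as the pieces of $S$ and are arranged in the same way, so we use the same names for both. Let $E(P,\tau)$ be $1$ if the side $\tau$ meets the closed piece $P$, and $0$ otherwise. We claim that the row and column sums of $E$ are polylogarithmic.

Two circles centered on $\RR$ cross only if each encloses one of the two real points of the other. A circle that crosses a gap encloses one of the two adjacent handles. Both the dyadic and the new circles have depth at most $C\log(g)$. It follows that every side meets at most $C\log(g)$ new circles, and that every new circle meets at most $C\log(g)$ sides. The first statement bounds the column sums.

For the row sums, consider a side that meets a piece $P$. Either it crosses $\partial P$, or it lies in one of the handles of $P$, or it has an endpoint in $P\cap(\RR\cup\{\infty\})$. The piece has polylogarithmically many boundary circles and handles, so it meets polylogarithmically many gaps. Each gap contains at most $C\log(g)$ vertices of the tiling. This proves the claim.

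In particular, the tiling induces on each piece a cell decomposition with polylogarithmically many edges. (In the outermost piece we add one edge to reach the removed disk.) Map each piece of $S$ to the corresponding piece of $Z_g$, respecting orientations and boundary components. By Lemma \ref{lem:crude}, we can do so in such a way that every component of $\calA\cap P$ crosses the tiling polylogarithmically many times.

To combine these maps, thicken every new circle to a thin annulus and extend the maps across it. The strands of $\calA$ in the annulus are disjoint. So after composing with a power of the Dehn twist along the circle, each of them goes at most twice around, and crosses at most $C\log(g)$ sides. Finally, map $\Delta$ to the removed disk.

The edges of the spanning tree cross no side. For the other edges we have
\[
M(a,\tau)\le\log(g)^C\sum_P m(a,P)\,E(P,\tau).
\]
All entries are nonnegative, so $\|M\|\le\log(g)^C\|m\|\,\|E\|$. Proposition \ref{prop:nested} bounds $\|m\|$, and Schur's test shows that $\|E\|$ is polylogarithmic.
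\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:negami}]
We may ignore isolated vertices, and make both graphs connected by at most doubling their numbers of edges. Suppose first that both have first Betti number at least $g$. Draw them on $Z_g$ as in the proof of Theorem \ref{thm:draw}.

For a hexagon $H$, let $x_H$ and $x'_H$ be the numbers of points in which the two drawings cross $\partial H$. The vector of column sums of $M$ has norm at most $\|M\|\sqrt n$, so
\[
\sum_H x_H^2\le C\|M\|^2\,n\le\log(g)^C\,n^2 .
\]
The same holds for $x'_H$ and $n'$.

Identify each hexagon with a round disk. By an isotopy supported in the hexagons, shrink the spanning tree of $G$, and the edges that cross no side, to a tiny neighborhood of a point. Then make the rest of $G$ consist of straight segments, of which at most $x_H$ lie in $H$. Do the same for $G'$, independently and generically. The number of crossings is now at most $\sum_Hx_Hx'_H$, which is at most $\log(g)^C\, nn'$ by the Cauchy--Schwarz inequality.

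In general, replace every edge of both graphs by $g+1$ parallel copies, and apply the case just treated. Then keep one copy of each edge, chosen independently and uniformly. This recovers the original embeddings up to isotopy, and divides the expected number of crossings by $(g+1)^2$.
\end{proof}

\section{The proof of the main theorem}\label{sec:proof}

We now fix $\eps\in(0,1]$, and allow constants to depend on it. What remains is to show that the norm of a crossing matrix controls the Teichm\"uller distance.

\begin{prop}\label{prop:center}
Every $X\in\calM_g^{\eps}$ satisfies $\dT(X,Z_g)\le\frac12\log(g)+C\log\log(g)$.
\end{prop}

\begin{proof}
Let $G$ be the $1$-skeleton of a Delaunay triangulation of a maximal $\eps/10$-separated subset of $X$. Its triangles have diameter at most $\eps/5$, and its first Betti number is at least $2g$. It has $n\le Cg$ edges, and every ball of radius $\eps$ meets at most $C$ of them. Let $f\colon X\to Z_g$ and $M$ be given by Theorem \ref{thm:draw}.

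Kerckhoff's formula \cite{Ker} expresses the Teichm\"uller distance between marked surfaces in terms of extremal lengths. It gives
\begin{equation}\label{eq:ker}
\dT(X,Z_g)\le\frac12\log\,\sup_\gamma\frac{\Ext_{Z_g}(f(\gamma))}{\Ext_X(\gamma)},
\end{equation}
where $\gamma$ runs over the homotopy classes of essential simple closed curves. Here $\Ext_X(\gamma)$ is the supremum of $\ell_\sigma(\gamma)^2/\mathrm{area}(\sigma)$ over all conformal metrics $\sigma$, and $\ell_\sigma(\gamma)$ is the infimum of the $\sigma$-lengths of the curves in the class.

Fix $\gamma$. By the theorem of Jenkins and Strebel \cite{Str}, the supremum that defines $\Ext_{Z_g}(f(\gamma))$ is attained by the flat metric of a holomorphic quadratic differential of area $1$. Write this metric as $\rho$ times the hyperbolic metric, so that
\[
\Ext_{Z_g}(f(\gamma))=\ell_\rho(f(\gamma))^2 .
\]
Since $Z_g$ has systole $1$, the mean value inequality for holomorphic functions gives $\rho(z)^2\le C\int_{B(z,1/2)}\rho^2$ for every point $z$. Let $a_\tau$ be the maximum of $\rho$ on the hexagons adjacent to the side $\tau$. The tiling has bounded geometry, so $\sum_\tau a_\tau^2\le C$.

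Put $b=Ma$, a vector indexed by the edges of $G$, and note that $\sum_e b_e^2\le C\|M\|^2$. A closed curve in $Z_g$ is homotopic to the curve through the centers of the hexagons that it visits. Hence every closed edge path $e_1,\ldots,e_k$ in $G$ that represents $\gamma$ satisfies
\begin{equation}\label{eq:path}
\ell_\rho(f(\gamma))\le C\,(b_{e_1}+\cdots+b_{e_k}).
\end{equation}

We transfer these weights to $X$. Consider the conformal metric whose density with respect to the hyperbolic metric is
\[
\sigma(x)=\sum_{e\,:\ \mathrm{d}(x,e)\le\eps}b_e .
\]
Each sum has at most $C$ terms, and each edge contributes on a set of area at most $C$. So $\mathrm{area}(\sigma)\le C\|M\|^2$.

Let $\gamma'$ be a rectifiable curve in the class $\gamma$. Its hyperbolic length is at least $\eps$, so we can divide it into segments of length between $\eps/20$ and $\eps/10$. Move each division point to a vertex of a triangle that contains it. The triangles that meet a given segment lie in an embedded ball. So we can replace the segment by a homotopic simple edge path in these triangles.

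Every edge of this path is within distance $\eps$ of every point of the segment. Thus $\sigma$ is at least the total $b$-weight of the path along the whole segment. Summing over the segments and using \eqref{eq:path}, we find that the $\sigma$-length of $\gamma'$ is at least $c\,\ell_\rho(f(\gamma))$. Therefore
\[
\Ext_X(\gamma)\ge\frac{\ell_\sigma(\gamma)^2}{\mathrm{area}(\sigma)}\ge\frac{c}{\|M\|^2}\,\Ext_{Z_g}(f(\gamma)).
\]
By \eqref{eq:ker} and Theorem \ref{thm:draw},
\[
\dT(X,Z_g)\le\log\|M\|+C\le\tfrac12\log(g)+C\log\log(g). \qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Proposition \ref{prop:center} is the second statement, and the upper bound on the diameter follows from it by the triangle inequality.

For the lower bound we may assume that $g$ is large. Mirzakhani \cite{Mir} proved that a Weil--Petersson random surface has Cheeger constant at least $0.09$ with probability tending to $1$. Mirzakhani and Petri \cite{MiP} proved that the probability that its systole is at least $1$ has a positive limit. So there is a surface $X\in\calM_g^{\eps}$ with Cheeger constant at least $0.09$. The necklace $N_g$ also belongs to $\calM_g^{\eps}$, and Proposition \ref{prop:lower} gives $\dT(X,N_g)\ge\log(g)-C$.
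\end{proof}

\end{document}
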